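\documentclass[12pt]{amsart}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{teo}{Theorem}[section]
\newtheorem{prop}[teo]{Proposition}
\newtheorem{lem}[teo]{Lemma}
\newtheorem{cor}[teo]{Corollary}
\newtheorem{ques}[teo]{Question}
\newtheorem{defini}[teo]{Definition}

\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\FC}{{\rm FC}}
\newcommand{\Comm}{{\rm Comm}}
\newcommand{\SL}{{\rm SL}}
\newcommand{\Out}{{\rm Out}}
\newcommand{\cyc}{\langle t\rangle}

\title[Contractible Rips complexes]{Contractible Rips complexes for groups with torsion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Zaremsky has asked whether a group acting properly and cocompactly on a contractible complex always has a contractible Rips complex. We prove that it does if it is residually finite, or if it has a non-elementary action on a hyperbolic space. This includes $\SL_n(\ZZ)$, mapping class groups and $\Out(F_n)$. More precisely, we show that a counterexample would be an infinite torsion group, or else would be locally covered by the solutions of boundedly many cubic equations without being virtually nilpotent. Outside these two classes, we also prove that every group of type $F_n$ has an $(n-1)$-connected Rips complex.
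\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsection{Background and motivation}
Let $\Gamma$ be a group with a finite generating set $S$. The {\it Rips complex} $P_r(\Gamma,S)$ has as simplices the finite subsets of $\Gamma$ of diameter at most $r$ in the word metric. Rips proved that, if $\Gamma$ is hyperbolic, then $P_r(\Gamma,S)$ is contractible for large $r$ (see \cite{BH}, III.$\Gamma$.3.23). Meintrup and Schick \cite{MS} showed that it is even a model for the classifying space $\underline{E}\Gamma$ for proper actions.

The action of $\Gamma$ on $P_r(\Gamma,S)$ is proper and cocompact. A group with such an action on a contractible simplicial complex is said to be {\it of type $F_*$}. A group with such an action on an $(n-1)$-connected complex is {\it of type $F_n$}, and in this case the action may be taken to be free. It is natural to ask whether Rips complexes detect these properties.

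\begin{ques}\label{question}
Let $\Gamma$ be a finitely generated group.
\begin{enumerate}
\item[(a)] If $\Gamma$ is of type $F_*$, is $P_r(\Gamma,S)$ contractible for some $S$ and $r$?
\item[(b)] If $\Gamma$ is of type $F_n$, is $P_r(\Gamma,S)$ $(n-1)$-connected for some $S$ and $r$?
\end{enumerate}
\end{ques}

Part (a) is Question 1.1 of Hulbert--Zaremsky \cite{HZ}. Both parts are raised by Decker--Zaremsky \cite{DZ}, who note that (b) holds for $n\leq 2$ and record it as open for $n\geq 3$.

The known cases of (a) come from various forms of non-positive curvature. Zaremsky \cite{Z1} gave Morse-theoretic criteria for contractibility, which apply, for instance, to orbits in asymptotically CAT(0) spaces. Helly groups, among them right-angled Artin groups, are treated in \cite{CCGHO}. The case of $\ZZ^n$ with its standard generators was settled by Virk \cite{V} (see also \cite{Z2}). Recent work concerns right-angled Artin groups with their standard generators \cite{HZ}, graphs of groups with finite edge groups \cite{LS} and affine Coxeter groups \cite{DZ}.

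In this paper we use no geometry on $\Gamma$, except when it is virtually nilpotent. We start from a complex on which $\Gamma$ acts, possibly with non-trivial finite stabilisers, and we build a generating set whose relations of length three reproduce that complex up to homotopy. The main obstacle is that certain cubic relations may be unavoidable. For example, a generator of order three always spans a triangle, and the Euclidean group $\ZZ^2\rtimes\ZZ/3$ cannot be generated without one. We call a set of the form
\begin{align*}
\{g\in\Gamma: gagbgc=1\}\quad\text{or}\quad\{g\in\Gamma: gagbg^{-1}c=1\},
\end{align*}
where $a,b,c\in\Gamma$, a {\it cubic set}. We say that $\Gamma$ is {\it cubically covered} if there exists $D$ such that every finite subset of $\Gamma$ lies in a union of $D$ cubic sets.

\begin{teo}\label{main}
Let $\Gamma$ be a finitely generated group. Suppose that $\Gamma$ is virtually nilpotent, or that $\Gamma$ has an element of infinite order and is not cubically covered. Then both parts of Question \ref{question} have a positive answer for $\Gamma$, with $r=1$.
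\end{teo}

\begin{cor}\label{classes}
Both parts of Question \ref{question} have a positive answer for the following finitely generated groups.
\begin{enumerate}
\item[(i)] Residually finite groups, where for part (b) we exclude infinite torsion groups.
\item[(ii)] Groups acting transitively on an infinite set in such a way that some element has a finite, non-empty set of periodic points.
\end{enumerate}
\end{cor}

By (i), every linear group of type $F_*$ has a contractible Rips complex. In particular, so does every arithmetic group \cite{BS}. The same holds for mapping class groups and $\Out(F_n)$, which are residually finite \cite{Gro} and of type $F_*$ \cite{Ha}, \cite{CV}. Class (ii) contains every group acting on a hyperbolic space with two independent loxodromic elements, and it contains Thompson's groups $F$, $T$ and $V$.

Theorem \ref{main} falls short of a complete answer to Question \ref{question}. It leaves out infinite torsion groups, and cubically covered groups that are not virtually nilpotent. We know of no group of type $F_*$ of the first kind, and of no finitely generated group of the second kind. We also make no claim about a prescribed generating set, or about all large $r$.

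\subsection{Overview of the results}
Section \ref{s2} collects facts about flag complexes and commensurators, and introduces the notion of genericity used throughout.

In Section \ref{s3}, we state Theorem \ref{real}. It says that, for most groups, Rips complexes realise essentially every connected, proper, cocompact equivariant homotopy type. We deduce Theorem \ref{main} for groups that are not virtually nilpotent, together with an analogue of the theorem of Meintrup and Schick (Corollary \ref{proper}).

Sections \ref{s4} and \ref{s5} contain two criteria. Proposition \ref{notsmall} shows that a bounded number of short equations can always be avoided inside one finite set, whatever their coefficients. Proposition \ref{broken} shows that unwanted relations between our generators are equations of this kind.

We prove Theorem \ref{real} in Sections \ref{s6} and \ref{s7}. A Rips complex has a single orbit of vertices, so the task is to
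\begin{itemize}
\item merge the orbits of vertices of the given complex without creating new triangles;
\item add further generators that kill the loops created by merging, and do nothing else.
\end{itemize}

In Section \ref{s8}, we treat virtually nilpotent groups by a direct argument. In Sections \ref{s9} and \ref{s10}, we prove the two parts of Corollary \ref{classes}.

\section{Preliminaries}\label{s2}

We write $x^y:=y^{-1}xy$ and $[x,y]:=x^{-1}x^y$. Generating sets are symmetric and do not contain $1$.

\subsection{Flag complexes}
A simplicial complex is {\it flag} if every finite set of pairwise adjacent vertices is a simplex. Thus $P(\Gamma,S):=P_1(\Gamma,S)$ is the flag complex of the Cayley graph.

\begin{lem}\label{edge}
Let $K$ be a flag complex and let $K'$ be the flag complex obtained by joining two non-adjacent vertices $x$ and $y$. If their common neighbours span a contractible subcomplex $M$, then $K\to K'$ is a homotopy equivalence.
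\end{lem}

\begin{proof}
The contractible complex $[x,y]*M$ is attached to $K$ along the suspension of $M$, which is contractible.
\end{proof}

By compactness and Whitehead's theorem, the same holds for any well-ordered sequence of such additions.

\begin{lem}\label{blowup}
Let $\Gamma$ act on a flag complex $K$, and let $\pi$ be an equivariant surjection with finite fibres from a $\Gamma$-set to the set of vertices of $K$. The finite subsets whose image is a simplex form a flag complex $K'$, and $\pi:K'\to K$ is a $\Gamma$-homotopy equivalence.
\end{lem}

\begin{proof}
Sending each vertex to the barycentre of its fibre defines an equivariant section. The straight-line homotopy retracts $K'$ onto its image.
\end{proof}

\subsection{Sparse generating sets of $\ZZ$}

\begin{lem}\label{chain}
Let $p\in\{2,3\}$, let $n\geq 0$ and let $C:=\{\pm p^j,\pm 2p^j:0\leq j\leq n\}$. Then $P(\ZZ,C)$ is contractible.
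\end{lem}

\begin{proof}
Start from the line $P(\ZZ,\{\pm1\})$ and add the other edges in order of increasing length. When $\{a,a+c\}$ is added, the common neighbours of its ends lie strictly between them. If $c$ is even, the only one is $a+c/2$. If $c$ is a power of $3$, they are $a+c/3$ and $a+2c/3$, which are adjacent. Hence Lemma \ref{edge} applies.
\end{proof}

\subsection{The FC-centre and commensurators}
Let $\Gamma$ be finitely generated. The elements whose centraliser has finite index form a normal subgroup, denoted $\FC$. If $\FC$ has finite index, then it is finitely generated and its centre has finite index, so $\Gamma$ is virtually abelian. By Dicman's Lemma (\cite{Ro}, 14.5.7), every torsion element of $\FC$ lies in a finite normal subgroup of $\Gamma$.

For $t\in\Gamma$ of infinite order, let $\Comm(t)$ be the group of those $g$ such that $gt^mg^{-1}=t^n$ for some non-zero $m$ and $n$. Setting $\Delta(g):=n/m$ defines a homomorphism $\Delta:\Comm(t)\to\QQ^\times$.

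\begin{lem}\label{chooset}
Suppose that $\Gamma$ is neither virtually abelian nor a torsion group. Then there exist $t\in\Gamma$ of infinite order, $p\in\{2,3\}$, a subgroup $N\ni t$ of infinite index and a subgroup $\Gamma_0\ni t$ of finite index such that
\begin{enumerate}
\item[(i)] if $gt^{2p^j}g^{-1}\in\cyc$ for some $j\geq 0$, then $g\in N$;
\item[(ii)] if $g\in\Gamma_0\setminus N$ belongs to $\Comm(t)$, then $\Delta(g)=1$.
\end{enumerate}
\end{lem}

\begin{proof}
If $\Comm(t)$ has infinite index for some $t$ of infinite order, take $N:=\Comm(t)$, $\Gamma_0:=\Gamma$ and $p:=2$. Assume, then, that it always has finite index.

For every such $t$, the homomorphism $\Delta$ takes values in $\{\pm1\}$. Indeed, if $|\Delta(g)|\neq1$, then $g$ has infinite order, so $t^mg^at^{-m}=g^{a'}$ for some non-zero $m$, $a$ and $a'$. Applying $\Delta$ gives $a=a'$. Then $g^a$ commutes with $t^m$, so $\Delta(g)^a=1$, a contradiction. Therefore $\ker\Delta$ has finite index and, being finitely generated, it centralises a non-trivial power of $t$.

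In particular, there is $z\in\FC$ of infinite order. The centraliser of $z$ has infinite, finitely generated image in $\Gamma/\FC$, so it contains an element $g$ with $g^2\notin\FC$. One of $g$ and $gz$ has infinite order, and we take this to be $t$. The order of $t^2$ modulo $\FC$ is finite and greater than $1$. Choose $p\in\{2,3\}$ such that this order is not a power of $p$.

The normalisers of the groups $\langle t^{2p^j}\rangle$ form an increasing sequence of subgroups of infinite index. Their union $N$ has infinite index, because subgroups of finite index are finitely generated. Put $\Gamma_0:=\ker\Delta$. Then (ii) is clear, and (i) holds because $\Delta=\pm1$.
\end{proof}

\subsection{Generic exponents}\label{generic}
Fix $p\in\{2,3\}$ and a non-principal ultrafilter on $\Pi:=\{p^j:j\geq0\}$. Let $x_1,\ldots,x_m$ be an ordered list of variables ranging over $\Pi$. A property holds {\it generically} if, for almost all $x_1$, for almost all $x_2$, \ldots, for almost all $x_m$, it is true. This defines an ultrafilter on $\Pi^m$. Hence, either a property or its negation holds generically, and finitely many generic properties can be satisfied at once. Inserting unused variables in the list changes nothing.

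\begin{lem}\label{gen}
\begin{enumerate}
\item[(i)] If a property holds generically, then, for each $i$, it holds at two tuples that differ exactly in the $i$-th coordinate.
\item[(ii)] Let $f$ be an affine function with rational coefficients. Suppose that $f$ involves at least two variables, or one variable and a non-zero constant term. Then, generically, $|f|\notin\Pi\cup2\Pi$.
\end{enumerate}
\end{lem}

\begin{proof}
For (i), insert a variable $x_i'$ directly after $x_i$. Generically, $x_i'\neq x_i$ and the property holds with either of them.

For (ii), write $f=ax+r$, where $x$ is the last variable involved. Generically $r\neq0$, by hypothesis or by (i). For fixed $r\neq0$, the numbers $|f|/x$ tend to $|a|$ as $x\to\infty$ and eventually differ from it. Only finitely many of them lie in $\{p^j,2p^j:j\in\ZZ\}$, since this set has no non-zero accumulation point.
\end{proof}

\section{Formulating the realisation theorem}\label{s3}

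\begin{teo}\label{real}
Let $\Gamma$ be a finitely generated group that is not virtually abelian, not a torsion group and not cubically covered. Let $\Gamma$ act properly and cocompactly on a connected simplicial complex $W$, and suppose that no non-trivial element of $\FC$ fixes a point of $W$. Then $\Gamma$ has a finite generating set $S$ such that $P(\Gamma,S)$ is $\Gamma$-homotopy equivalent to $W$.
\end{teo}

We first derive its consequences.

\begin{proof}[Proof of Theorem \ref{main}]
Virtually nilpotent groups are covered by Theorem \ref{nilp} below. For the other groups, part (b) follows by applying Theorem \ref{real} to an $(n-1)$-connected complex with a free cocompact action.

For part (a), let $\Gamma$ act properly and cocompactly on a contractible complex $W$. By Smith theory (\cite{Br}, Chapter III), every subgroup of prime power order fixes a point. The finite subgroups of $\Gamma$ therefore have bounded order, and $\Gamma$ has a largest finite normal subgroup $F$. The orbit space of a finite group acting simplicially on a contractible complex of finite dimension is contractible \cite{Ol}. Hence $W/F$ is contractible, and it is simplicial after subdivision.

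The group $\Gamma/F$ is neither virtually abelian nor torsion. It is not cubically covered, because the preimage of a cubic set is a union of $|F|$ cubic sets. By Dicman's Lemma, its FC-centre is torsion-free. Theorem \ref{real} thus gives a contractible complex $P(\Gamma/F,\overline S)$. Let $S$ be the set of non-trivial elements of $\Gamma$ with image in $\overline S\cup\{1\}$. Then $P(\Gamma,S)$ is contractible, by Lemma \ref{blowup}.
\end{proof}

\begin{cor}\label{proper}
Let $\Gamma$ be as in Theorem \ref{real}. If $\underline{E}\Gamma$ has a cocompact model, then the barycentric subdivision of some $P(\Gamma,S)$ is such a model.
\end{cor}

\begin{proof}
Let $W$ be a cocompact simplicial model. With $F$ as above, the fixed set $W^F$ is again a cocompact model. Repeat the last proof with $W^F$ in place of $W/F$.
\end{proof}

\section{The criterion for avoiding equations}\label{s4}

Let $\Gamma$ be an infinite, finitely generated group. A {\it basic set} is a coset of a subgroup of infinite index, a {\it quadratic set} $\{g:gagb=1\}$, or a cubic set. Each of these three families is stable under left and right translation.

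\begin{defini}
A subset of $\Gamma$ is $D$-small if each of its finite subsets lies in a union of $D$ basic sets. It is small if it is $D$-small for some $D$.
\end{defini}

Finite unions and translates of small sets are small. We will often use the following observation. Let $Z_x\subseteq\Gamma$ depend on the variables of Section \ref{generic}, and suppose that $Z_x$ is generically contained in a basic set. Then
\begin{align}\label{limit}
\{g\in\Gamma: g\in Z_x\text{ generically}\}\ \text{ is $1$-small,}
\end{align}
because each finite subset of it lies in one such $Z_x$.

\begin{prop}\label{notsmall}
If $\Gamma$ is neither virtually abelian nor cubically covered, then no subgroup of finite index in $\Gamma$ is small.
\end{prop}

\begin{proof}
It suffices to treat $\Gamma$ itself. Suppose that it is $D$-small. Exhaust $\Gamma$ by finite sets and cover each by $D$ basic sets. Passing to a subsequence, we obtain $\Gamma=Z_1\cup\cdots\cup Z_D$, where each $Z_i$ is a pointwise limit of basic sets from one of the three families.

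A limit of subgroups of infinite index has infinite index, since subgroups of finite index are finitely generated. Hence a limit from the first family is empty or belongs to that family.

If $g$ and $hg$ both satisfy $gagb=1$, then $(ga)h(ga)^{-1}=h^{-1}$. Therefore, if $g$, $hg$, $g'$ and $hg'$ lie in one quadratic set, then $g'g^{-1}$ centralises $h$. This property passes to limits.

Choose $h_0,\ldots,h_D$ distinct modulo $\FC$. For any $g$, two elements $h_jg$ and $h_kg$ lie in the same $Z_i$. If $Z_i$ is a limit of quadratic sets, this confines $g$ to one coset, depending only on $i$, $j$ and $k$, of a subgroup of infinite index. Thus
\begin{align*}
\Gamma=U\cup H_1F\cup\cdots\cup H_nF,
\end{align*}
where $F$ is finite, the $H_i$ are subgroups of infinite index, and the finite subsets of $U$ are covered by boundedly many cubic sets.

We conclude as in B.~H.~Neumann's covering lemma \cite{Ne}. Choose a coset $H_ny$ disjoint from $H_nF$. It lies in $U\cup H_1F\cup\cdots\cup H_{n-1}F$, so $H_nF$ lies in finitely many right translates of this set. After enlarging $U$ and $F$, we may therefore omit $H_n$. By induction, $\Gamma$ is cubically covered, which is a contradiction.
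\end{proof}

\section{The criterion for excluding relations}\label{s5}

Until the end of Section \ref{s7}, $\Gamma$ is as in Theorem \ref{real}, and $t$, $p$, $N$ and $\Gamma_0$ are as in Lemma \ref{chooset}.

\subsection{Markings and labels}
Let $\Gamma$ act cocompactly on a simplicial complex $K$, and freely on its vertices. We call the orbits of vertices {\it types}, and the orbits of oriented edges {\it arrows}. An arrow is a {\it loop} if its two ends have the same type. It is {\it simple} if it is not a loop and no other arrow has the same initial and terminal types. We assume that
\begin{align}\label{star}
\begin{gathered}
\text{if $\gamma\neq1$ moves some vertex by a distance at most $2$,}\\
\text{then $\gamma$ has finite order and $\gamma\notin\FC$.}
\end{gathered}
\end{align}

A {\it marking} is a choice of a vertex $\tilde v$ of each type $v$. An arrow $e$ from $v$ to $w$ is then the orbit of a unique edge $(\tilde v,\gamma\tilde w)$, and we call $\gamma$ the {\it constant} of $e$. We attach a variable $x_v\in\Pi$ to each type and define the {\it label} of $e$ to be
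\begin{align*}
s(e):=t^{-x_v}\gamma t^{x_w}.
\end{align*}
For given values of the variables, the labels are the constants of the marking $(t^{-x_v}\tilde v)_v$. They will be among our generators.

\subsection{Words}
A {\it word} is a sequence of one, two or three arrows, read cyclically. Its {\it value} is the product of the labels, up to conjugacy. A word is {\it reduced} if it has length one or if no arrow is followed by its reverse. A {\it break} is a place where the terminal type of an arrow differs from the initial type of the next, and we call these two types {\it break types}.

A word without breaks has trivial value if and only if it comes from a closed edge path in $K$. In any other word, the breaks divide the arrows into {\it blocks}. The product of the labels along a block from $v$ to $w$ has the form $t^{-x_v}\delta t^{x_w}$, where $\delta$ depends on the marking only through $\tilde v$ and $\tilde w$.

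\begin{prop}\label{broken}
Let $z$ be a break type of a reduced word. Suppose that each block consisting of one arrow, neither end of which has type $z$, has its label generically outside $\FC$. Change the marking by replacing $\tilde z$ with $g^{-1}\tilde z$. Then the set of $g$ for which the value of the word is generically trivial is $1$-small.
\end{prop}

\begin{proof}
Fix generic values of the variables and put $u:=gt^{x_z}$. The value depends on $g$ only through a factor $u$ at the end of each block ending in $z$, and a factor $u^{-1}$ at the start of each block starting in $z$. Each break contributes at most one factor, so there are one, two or three of them.

If there is one factor, the value is trivial for exactly one $u$. If there are three, or two of the same sign, the solutions form a cubic or a quadratic set. Suppose that there are two of opposite signs. If they belong to the same block, then this block has at most two arrows and equals $u^{-1}\delta u$, where $\delta\notin\FC$ by (\ref{star}). Otherwise, the block starting in $z$ cannot directly follow the block ending in $z$. A third block lies between them, and the value contains $usu^{-1}$ with $s\notin\FC$. In both cases the solutions lie in one coset of a centraliser of infinite index. The result follows from (\ref{limit}).
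\end{proof}

\subsection{Products lying in $\cyc$}

\begin{lem}\label{pair}
Let $X$, $Y$, $X'$ and $Y'$ be sums of variables and let $\gamma,\gamma'\in\Gamma$. If $t^{-X}\gamma t^{Y}\cdot t^{-X'}\gamma't^{Y'}$ lies generically in $\cyc$, then it is generically equal to $t^m$, where
\begin{align*}
m=\lambda(Y-X')-X+Y'+\mu
\end{align*}
for some fixed $\lambda\in\QQ^\times$ and $\mu\in\QQ$. If $Y\neq X'$, then $\gamma\in\Comm(t)$ and $\lambda=\Delta(\gamma)$.
\end{lem}

\begin{proof}
This is clear if $Y=X'$. Otherwise, by Lemma \ref{gen} (i), the equation $\gamma t^U\gamma'=t^V$ has solutions with two different values of $U$. Any two solutions satisfy $\gamma t^{U_1-U_2}\gamma^{-1}=t^{V_1-V_2}$. Hence $\gamma\in\Comm(t)$, and $V-\Delta(\gamma)U$ takes the same value $\mu$ on all solutions.
\end{proof}

Note that, if each of $X$, $Y$, $X'$ and $Y'$ is a single variable, then the coefficients of the variables in $m$ add up to zero. In that case $m$ is constant or involves at least two variables.

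\section{Constructing the generators}\label{s6}

Let $W$ be as in Theorem \ref{real}. Variables are ordered as they are introduced.

\subsection{The core}
Each point of $W$ has a neighbourhood $U$ such that $\gamma U$ meets $U$ only if $\gamma$ fixes that point. Subdivide $W$ barycentrically until it is flag and every closed star lies in such a neighbourhood. Let $V_1$ be a set of representatives for the orbits of vertices, and apply Lemma \ref{blowup} to the map $(\gamma,v)\mapsto\gamma v$ on $\Gamma\times V_1$. We obtain a flag complex $K_1$, on whose vertices $\Gamma$ acts freely. An element moving a vertex of $K_1$ by at most $2$ fixes a point of $W$, so $K_1$ satisfies (\ref{star}).

Choose an edge $\{a,a'\}$ in each orbit of edges of $K_1$. Attach along it the cone, with a new apex $m$, over a pentagon $a,u_1,u_2,u_3,a'$ with three new vertices. Attach a separate copy of this cone for each element of $\Gamma$. The result is a flag complex $K$, which retracts equivariantly onto $K_1$ by deformation. We call it the {\it core}. It satisfies (\ref{star}): the cones do not shorten distances in $K_1$, and if $\gamma\neq1$ moves one of the new vertices above by at most $2$, then it moves $a$ or $a'$ by at most $1$.

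The edges $au_1$, $u_1u_2$, $u_2u_3$, $u_3a'$ and $mu_2$ define simple arrows. Their translates form a connected graph $\widetilde G_0$ containing all vertices of $K$, and $G_0:=\Gamma\backslash\widetilde G_0$ is a finite simplicial graph without triangles. Fix a vertex $o$ and a spanning tree $T_0$ of $G_0$, directed away from $o$.

\subsection{Admissible constants}

\begin{defini}
Let $q\geq0$ be an integer. An element $b\in\Gamma_0\setminus N$ is $q$-admissible if the following holds for each ordering of three variables $x$, $x'$ and $y$. For all $U_1$, $U_2$ and $U_3$ of the form
\begin{align*}
\pm(y-Z)+\epsilon,\quad\text{where }Z\in\{x,x',x+x'\}\text{ and }\epsilon\in\{0,\pm q\},
\end{align*}
we have, generically, $bt^{U_1}\notin\FC$ and $bt^{U_1}bt^{U_2}bt^{U_3}\neq1$.
\end{defini}

We say {\it admissible} for $0$-admissible; every $q$-admissible element is admissible. By (\ref{limit}), the elements of $\Gamma_0$ that are not $q$-admissible form a small set. By Proposition \ref{notsmall}, the set of $q$-admissible elements is therefore not small.

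\subsection{Marking the core}\label{markcore}
We mark $K$ so that the arrows of $T_0$ have admissible constants and so that, generically,
\begin{enumerate}
\item[(K1)] no label lies in $\cyc\cup\FC$;
\item[(K2)] no reduced word with a break has trivial value.
\end{enumerate}
For loops, (K1) follows from (\ref{star}). List the types, starting with $o$, so that each comes after its parent in $T_0$, and choose the vertices $\tilde z$ in this order. For $z\neq o$, choosing $\tilde z$ amounts to choosing the constant $b$ of the arrow of $T_0$ ending in $z$. At this step, we impose (K1) on the arrows between $z$ and earlier types, and (K2) on the words whose last break type is $z$. By (\ref{limit}) and Proposition \ref{broken}, this excludes a small set of $b$. So an admissible choice remains.

\subsection{The choice of $q$ and $B$}\label{chooseB}
Let $q\in\Pi$ exceed all the numbers $|\mu|$ obtained by applying Lemma \ref{pair} to two labels of $K$. Fix a $q$-admissible element $b_0$. Let $n_0$ be the number of loops of $K$ and put
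\begin{align*}
D:=3(24+n_0)^3+12.
\end{align*}
Choose a finite set $B$ of admissible elements that contains $b_0$ and the constants of $T_0$, and that is not covered by $D$ basic sets. The next complex will depend on $B$, and so it is important that $D$ has already been fixed.

\subsection{The extension}\label{extension}
Attach to $G_0$, at $o$, a wedge $R$ of cycles of length five, which we call {\it petals}. There is one petal for each $b\in B$, and one further petal, which we call {\it exceptional} and associate with $t^{-q}b_0$. As $\widetilde G_0$ is connected, the element associated with a petal is the product of the constants along some closed path in $G_0$ based at $o$. Attach a disc giving a homotopy from the petal to that path. Triangulate the interiors of the discs so as to obtain a simplicial complex $E_0$ in which $G_0\cup R$ is a full subcomplex. It retracts onto $G_0$ by deformation.

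Enlarge $G_0\cup R$ to a subgraph $G$ containing all vertices of $E_0$ by attaching trees, each at a single vertex. Then $G$ has no triangles. Subdivide each edge of $E_0$ outside $G$ at its midpoint, and then cone the boundary of each triangle of $E_0$ from its centre. Call the resulting complex $E$, and call the midpoints and centres {\it barycentres}.

The link of a centre is an induced cycle of length between four and six, and the other vertices span a graph without triangles. Hence $E$ is flag. Moreover, if two vertices of $G_0$ have a common neighbour outside $G_0$, then they are adjacent in $G_0$.

The $\Gamma$-covering $\widetilde G_0\to G_0$ extends to a $\Gamma$-covering $\widetilde E\to E$. Put
\begin{align*}
K^+:=K\cup_{\widetilde G_0}\widetilde E.
\end{align*}
By the previous paragraph, and since the arrows of $G_0$ are simple, $K^+$ is a flag complex. It is $\Gamma$-homotopy equivalent to $W$. All arrows of $E$ are simple in $K^+$, and $K^+$ satisfies (\ref{star}). Indeed, if two distinct vertices of one type are adjacent or have a common neighbour, then the edges concerned are not simple, and so lie in $K$.

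We now extend the marking. In each petal, direct the first, third and fifth edges forwards and the other two backwards. Direct the attached trees away from $G_0\cup R$. Mark the vertices of $G$ so that the edges of these trees, and the first four edges of each petal, have constant $b_0$. The fifth edge of the petal of $b$ then has constant $b$, and we call it $e_b$. The fifth edge $e_*$ of the exceptional petal has constant $t^{-q}b_0$. By admissibility, all these labels are generically outside $\cyc\cup\FC$.

It remains to mark the barycentres, and we take the midpoints first. For a barycentre $z$, choose an edge leading to $z$ from a vertex of $E_0$. The cone from $z$ over the earlier part of its link has at most twelve edges, and at most six of them contain $z$. We require that, generically,
\begin{enumerate}
\item[(E1)] the labels of the edges of this cone containing $z$ are outside $\cyc\cup\FC$;
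\item[(E2)] no reduced word in the arrows of this cone and the loops of $K$, having $z$ as a break type, has trivial value.
\end{enumerate}
By (\ref{limit}) and Proposition \ref{broken}, this excludes a $D$-small set of constants for the chosen edge. We may therefore take its constant in $B$.

Let $\ell\subseteq E$ be the union of $T_0$, the wedge $R$, the attached trees and the edges chosen for the barycentres. This graph contains every type of $K^+$, and $\pi_1(\ell,o)$ is free on the petals. Each of its directed edges other than $e_*$ has its constant in $B$.

\subsection{Ladders}
Let $f$ be a directed edge of $\ell$ that is not one of the $e_b$. Let $b$ be its constant or, if $f=e_*$, let $b:=b_0$. Let $y_1,y_2$ be the variables of the initial and terminal types of $e_b$, and let $y_7,y_8$ be those of $f$. Introduce four new variables $y_3,\ldots,y_6$, which we call {\it private} to $f$. With each of the intervals
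\begin{align*}
[1,2],\ [1,3],\ [2,3],\ [2,4],\ [3,4],\ \ldots,\ [6,8],\ [7,8]
\end{align*}
we associate a {\it rung}, with label $t^{-X}bt^{Y}$. Here $X$ is the sum of the $y_i$ with $i$ odd in the interval, and $Y$ is the sum of those with $i$ even. If $f=e_*$, we list $[1,3]$ twice, and we add $q$ to $X$ from its second appearance onwards.

We call this sequence the {\it ladder} of $f$. Its first and last labels are $s(e_b)$ and $s(f)$, and we identify its first and last rungs with $e_b$ and $f$. Consecutive labels differ, on the left or on the right, by a factor $t^{\pm y_i}$ or $t^{-q}$. We refer to these identities as the {\it ladder relations}.

The rungs whose intervals lie in $[i,i+2]$ form the $i$-th {\it slide}. Their labels lie in a single coset $\cyc s$ if $i$ is odd, and in a single coset $s\cyc$ if $i$ is even. The product of any three of them is conjugate to one of the elements $bt^{U_1}bt^{U_2}bt^{U_3}$ in the definition of admissibility. In a slide, the exponents of two distinct rungs that are not consecutive differ, up to sign, by one of
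\begin{align}\label{diffs}
y_i-y_{i+2},\qquad y_1-y_3-q,\qquad y_3+q,\qquad y_1-q.
\end{align}

\section{Identifying the Rips complex}\label{s7}

\subsection{Relations of length at most three}
A {\it letter} is an arrow of $K^+$, a rung, or the formal reverse of a rung. We now form words from letters. The {\it support} of a letter is the set of variables in its label. Each variable of the support occurs once in the label, except that the variable of a loop occurs twice. Put
\begin{align*}
C_\infty:=\{\pm c,\pm2c: c\in\Pi,\ c\geq q\}.
\end{align*}

\begin{prop}\label{relations}
The following hold generically.
\begin{enumerate}
\item[(i)] No letter has its label in $\cyc$, and none of the numbers (\ref{diffs}) lies in $C_\infty\cup\{0\}$.
\item[(ii)] A reduced word with trivial value comes from a closed edge path in $K^+$.
\item[(iii)] An identity $ss'=t^c$, where $s$ and $s'$ are labels of letters and $c\in C_\infty$, is a ladder relation or the inverse of one.
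\end{enumerate}
\end{prop}

\begin{proof}
Part (i) follows from (K1), (E1), admissibility and Lemma \ref{gen}.

For (ii), we begin with an observation. Let $b$ be admissible, and let $s=t^{-X}bt^Y$ and $s'=t^{-X'}bt^{Y'}$ be labels containing some variable $y$ on the same side. Then
\begin{align}\label{dagger}
\text{$ss'$ is not generically equal to an expression free of $y$.}
\end{align}
Otherwise, varying $y$ as in Lemma \ref{gen} (i) would give $st^ds't^d=ss'$ or $t^dst^ds'=ss'$ with $d\neq0$. Then $b$ would conjugate $t^d$ to $t^{-d}$, contrary to Lemma \ref{chooset} (ii). By (K2), (E2) and (\ref{dagger}), the square of the label of an arrow of $E$ is generically non-trivial.

There are finitely many words, so it suffices to consider a reduced word whose value is generically trivial. By Lemma \ref{gen} (i), no variable occurs exactly once in its labels.

\medskip
{\bf Case 1:} All letters are arrows of $K$. By (K2) there is no break, so the word comes from a closed path.

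\medskip
{\bf Case 2:} All letters are arrows of $K^+$, and a type $z$ outside $K$ occurs.

Suppose first that two different edges of $E$ at $z$ occur. The third letter must join their other ends. By Section \ref{extension}, the three edges bound a triangle of $E$. Let $z'$ be its vertex that is a centre. By (E2), $z'$ is not a break type. The two arrows at $z'$ therefore form a path, and the product of their labels is a label $s$ of the third edge. If the word had a break, its value would be $s^2$, which is not trivial. So it comes from a closed path.

Suppose now that only one edge at $z$ occurs. The word is then $ee$, $eee$, or $ee$ followed by a loop. If an end of $e$ is a barycentre, this is excluded by (E2). Otherwise, $e$ is an edge of $G$ outside $G_0$, and it is excluded by (\ref{dagger}) and admissibility.

\medskip
{\bf Case 3:} A private variable occurs. Two of the letters contain it, so they are rungs of one ladder, up to orientation. The union $I$ of their intervals has at most five elements, and so it does not meet both $\{1,2\}$ and $\{7,8\}$.

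Suppose that there is no third letter, or that it is a loop. The two supports then differ in at most one variable, so the rungs lie in one slide. By (\ref{dagger}), they have opposite orientations. As the word is reduced, they are distinct rungs, and the product of the two labels is conjugate to a non-trivial power of $t$. This is impossible, since the label of a loop has finite order.

Suppose that the third letter is not a loop. Its support lies in $\{y_i:i\in I\}$. It either contains a private variable, or has the support of $e_b$ or of $f$, which are simple. Hence it is a rung of the same ladder.

We claim that the three rungs lie in one slide. This is clear if two of the intervals coincide. Otherwise, write $I=[i,j]$. As $i$ and $j$ are each covered twice, the three intervals include
\begin{align*}
[i,i+1],\quad [i,i+2],\quad [j-2,j]\quad\text{and}\quad [j-1,j],
\end{align*}
which forces $j=i+2$.

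If the three orientations agree, the value is non-trivial by admissibility. If they do not, we have $ss'=s''$ for three labels in one left or right coset of $\cyc$. Then $s$ or $s'$ lies in $\cyc$, contrary to (i). So Case 3 does not arise, and (ii) is proved.

\medskip
For (iii), suppose that, generically, $ss'=t^m$ with $m\in C_\infty$. Then $m$ is given by Lemma \ref{pair} and, by Lemma \ref{gen} (ii), it involves at most one variable. Any variable occurring exactly once in $ss'$ is involved in $m$.

If both letters are arrows of $K$, then $m$ is a constant with $|m|<q$, which is impossible. Suppose that one letter is a loop and the other is not an arrow of $K$. If the latter has three variables, at least two of them occur exactly once. If it has two, at least one does, and the coefficients of $m$ add up to zero. Either way, $m$ involves two variables.

Hence neither letter is a loop, one of them is not an arrow of $K$, and their supports differ in at most one variable. Up to orientation, they are then the same edge of $E$, or rungs of one slide.

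In the first case, $s'=s$ because $m\neq0$, and $m=(\lambda+1)(Y-X)+\mu$. This forces $\lambda=-1$ and $s^2=t^\mu$ with $\mu\neq0$. But then $s$ commutes with $t^\mu$, so $\lambda=1$, a contradiction.

In the second case, suppose that the orientations agree. After inverting, both are positive. By Lemma \ref{chooset} (ii) we have $\lambda=1$, and $m=Y+Y'-X-X'+\mu$ involves at least two variables. So the orientations are opposite. Suppose that the slide is odd, the even case being symmetric, and write the two rungs as $s_1$ and $s_2=t^ds_1$. If $s_1^{-1}s_2=t^m$, then $s_1t^ms_1^{-1}\in\cyc$, so $s_1\in N$ by Lemma \ref{chooset} (i), contrary to admissibility. If $s_2s_1^{-1}=t^m$, then $d\in C_\infty$, and the rungs are consecutive by (i).
\end{proof}

\subsection{Proof of Theorem \ref{real}}
Give the variables values, all at least $q$, for which the conclusions of Proposition \ref{relations} hold. Let $q'$ be the largest of these values, and put
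\begin{align*}
C:=\{\pm c,\pm2c:c\in\Pi,\ q\leq c\leq q'\}.
\end{align*}
Let $S$ consist of the labels of all letters, together with the $t^c$ for $c\in C$. We call the edges of $P(\Gamma,S)$ given by the latter {\it $t$-edges}. We construct a complex $P$ with the homotopy type of $W$, and then show that it is $P(\Gamma,S)$.

By Lemma \ref{chain}, the quotient $q\ZZ\backslash P(q\ZZ,C)$ is a complex with one vertex, homotopy equivalent to a circle. Label its edges by the $t^c$, and let $\tau$ be the class of the edge $t^q$. Add an edge $e_b$ for each $b\in B$. Then, going along each ladder, add an edge for each further rung, together with a triangle expressing the ladder relation with the previous rung. Call the result $L$.

Each of the last additions is an elementary expansion. Hence $L$ is homotopy equivalent to a wedge of circles, and $\pi_1(L)$ has a basis consisting of $\tau$ and elements $\beta_b$, for $b\in B$, such that a rung with label $t^{-X}bt^Y$ represents $\tau^{-X/q}\beta_b\tau^{Y/q}$.

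Every edge of $\ell$ is also an edge of $L$. This defines a map $\varphi:\ell\to L$ that preserves labels. Up to conjugation by the fixed element $\tau^{x_o/q}$, it sends the petal of $b$ to $\beta_b$ and the exceptional petal to $\tau^{-1}\beta_{b_0}$. These elements form a basis, so $\varphi$ is a homotopy equivalence.

The labels define a $\Gamma$-covering $\widetilde L\to L$ with vertex set $\Gamma$. Its pullback under $\varphi$ is the preimage $\widetilde\ell\subseteq K^+$ of $\ell$. Therefore $\varphi$ lifts to a $\Gamma$-homotopy equivalence $\widetilde\ell\to\widetilde L$, sending $\gamma t^{-x_v}\tilde v$ to $\gamma$. By the gluing lemma, the pushout
\begin{align*}
P:=K^+\cup_{\widetilde\ell}\widetilde L
\end{align*}
is $\Gamma$-homotopy equivalent to $K^+$, and hence to $W$.

The vertex set of $P$ is $\Gamma$, and its cells are simplices. By Proposition \ref{relations}, distinct letters have distinct labels, and none of these lies in $\cyc$. The natural map $P\to P(\Gamma,S)$ is therefore an isomorphism on $1$-skeleta. It remains to show that a simplex $\sigma$ of $P(\Gamma,S)$ with at least three vertices is the image of exactly one cell of $P$. The cells of $K^+$ have no $t$-edges, and the ladder triangles have exactly one. The remaining cells have only $t$-edges.

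If all edges of $\sigma$ are $t$-edges, then $\sigma$ lies in a coset of $\langle t^q\rangle$, and it is a simplex of the corresponding copy of $P(q\ZZ,C)$.

If $\sigma$ has no $t$-edge, then each of its triangles lifts to $K^+$, by Proposition \ref{relations} (ii). Lifts of edges are unique, and any two edges of $\sigma$ at a common vertex lie in a triangle. The lifts therefore fit together to form a complete subgraph of $K^+$. This spans a simplex, since $K^+$ is flag.

Finally, suppose that $\sigma$ has edges of both kinds. Then so does one of its triangles. By Proposition \ref{relations} (i) and (iii), this is a ladder triangle, and it is determined by its two rungs. One of these rungs has three variables, so it is not an arrow of $K^+$. By the same proposition, the corresponding edge lies in exactly two triangles of $P(\Gamma,S)$, given by the previous rung and the next. Their third vertices differ by $t^{\pm d}$, where $d$ is one of the numbers (\ref{diffs}), and so they are not adjacent. Hence $\sigma$ is the ladder triangle itself.

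Thus $P=P(\Gamma,S)$. As this complex is connected, $S$ generates $\Gamma$. \qed

\section{Virtually nilpotent groups}\label{s8}

We combine the rescaling that makes nilmanifolds almost flat \cite{Gr} with the midpoint argument behind Zaremsky's Strong Link Criterion \cite{Z1}.

\begin{teo}\label{nilp}
Every finitely generated virtually nilpotent group $\Gamma$ has a finite generating set $S$ such that $P(\Gamma,S)$ is contractible.
\end{teo}

\begin{proof}
There exist a simply connected nilpotent Lie group $H$, a finite group $F$ of automorphisms of $H$, and a homomorphism $\Gamma\to H\rtimes F$ such that $\Gamma$ acts properly and cocompactly on $H$ (see \cite{De}, Chapter 3). Write the Lie algebra of $H$ as $\bigoplus_iV_i$, where $V_i$ is an $F$-invariant complement to the $(i+1)$-th term of the lower central series in the $i$-th. Give each $V_i$ an $F$-invariant Euclidean norm and, for $0<\epsilon\leq1$, put
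\begin{align*}
\Big\|\sum_iX_i\Big\|_\epsilon^2:=\sum_i\epsilon^{2i^2}|X_i|^2\quad\text{and}\quad\rho_\epsilon(x,y):=\|\log(x^{-1}y)\|_\epsilon.
\end{align*}
The function $\rho_\epsilon$ is symmetric and invariant under $H\rtimes F$. Since $(i+j)^2\geq i^2+j^2+2$, we have $\|[X,Y]\|_\epsilon\leq c\epsilon^2\|X\|_\epsilon\|Y\|_\epsilon$ for some constant $c$.

Let $\eta:=1/100$. By the Baker--Campbell--Hausdorff formula, there is $\epsilon_0$ such that, for all $\epsilon\leq\epsilon_0$,
\begin{align}\label{bch}
\|\log(e^Xe^Y)-X-Y\|_\epsilon\leq\eta\quad\text{whenever }\|X\|_\epsilon,\|Y\|_\epsilon\leq2.
\end{align}
By cocompactness, we may also assume that, for these $\epsilon$, each $x\in H$ satisfies $\rho_\epsilon(x,\gamma\cdot1)\leq\eta$ for some $\gamma\in\Gamma$. Regard $\rho_\epsilon$ as a function on $\Gamma\times\Gamma$ via the orbit of $1\in H$, and put
\begin{align*}
S_\epsilon:=\{\gamma\neq1:\rho_\epsilon(1,\gamma)\leq1\}.
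\end{align*}
These sets are finite, and they increase to $\Gamma\setminus\{1\}$ as $\epsilon$ decreases to $0$. The union of the complexes $P(\Gamma,S_\epsilon)$ is therefore contractible. Below $\epsilon_0$, new edges appear at a discrete set of values of $\epsilon$, and we add them one at a time. It suffices to show that Lemma \ref{edge} applies to each.

Let $\{x,y\}$ be an edge appearing at $\epsilon<\epsilon_0$, so that $\rho_\epsilon(x,y)=1$. The edges already present have $\rho_\epsilon\leq1$, and they include all those with $\rho_\epsilon<1$. After translating the orbit by an element of $H$, the images of $x$ and $y$ are $e^{-u/2}$ and $e^{u/2}$, where $\|u\|_\epsilon=1$. Choose $m\in\Gamma$ whose image $e^M$ satisfies $\|M\|_\epsilon\leq\eta$.

Let $z$ be $x$, $y$ or a common neighbour of the two, and let $e^Z$ be its image. By (\ref{bch}), $\|Z\pm u/2\|_\epsilon\leq1+\eta$. By the parallelogram law and (\ref{bch}),
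\begin{align*}
\rho_\epsilon(m,z)\leq\big((1+\eta)^2-1/4\big)^{1/2}+2\eta<1.
\end{align*}
It follows that $m$ differs from $x$ and $y$, and that the common neighbours span a cone with apex $m$. Hence $P(\Gamma,S_{\epsilon_0})$ is contractible.
\end{proof}

This completes the proof of Theorem \ref{main}.

\section{Residually finite groups}\label{s9}

The calculation below is modelled on the classical one for splitting automorphisms of order three.

\begin{prop}\label{profinite}
If $\Gamma$ is cubically covered, then its profinite completion is virtually nilpotent.
\end{prop}

\begin{proof}
By compactness, the completion has $D$ cubic sets whose union contains the image of $\Gamma$. These sets are closed, so they cover the completion, and one of them contains a coset $wH$ of an open normal subgroup. Let $gagbg^{\pm1}c=1$ be its equation. Substituting $g=wh$, and using the equation for $w$, we obtain
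\begin{align*}
\phi(h)\beta(h)^{\pm1}=1\quad\text{for all }h\in H.
\end{align*}
Here $\beta$ is an automorphism of $H$, and $\phi(h):=\alpha(h)h$ with $\alpha(h):=h^{aw}$.

If the sign is negative, then $\phi$ is a homomorphism. Hence $\alpha(k)$ commutes with $h$ for all $h,k\in H$, and $H$ is abelian.

If the sign is positive, then $\phi$ is an anti-automorphism. The identity $\phi(h^2)=\phi(h)^2$ shows that $h$ commutes with $\alpha(h)$. We may replace $w$ by any element of $wH$, so $h$ commutes with every $H$-conjugate of $\alpha(h)$.

Let $h,k\in H$, and put $u:=\alpha(h)$ and $v:=\alpha(k)$. The identity $\phi(hk)=\phi(k)\phi(h)$ reads $uvhk=vkuh$, that is, $u[u,v]hk=kuh$. The element $[u,v]$ lies in the normal closures of both $u$ and $v$, so it commutes with $h$ and $k$. Likewise $[k,u]$ commutes with $h$. Hence
\begin{align*}
[u,v]=[k,uh]=[k,h][k,u],
\end{align*}
and therefore
\begin{align*}
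[k,\alpha(h)]=[h,k]\,\alpha([h,k])=\phi([h,k]).
\end{align*}
If $k$ is conjugate to $h$ in $H$, the left-hand side is trivial, and so $[h,k]=1$. Thus $H$ is a $2$-Engel group, and it is nilpotent by Levi's theorem (\cite{Ro}, 12.3.6).
\end{proof}

\begin{proof}[Proof of Corollary \ref{classes} (i)]
By Proposition \ref{profinite}, a residually finite group is virtually nilpotent or is not cubically covered. In view of Theorem \ref{main}, it remains to see that an infinite residually finite group of type $F_*$ has an element of infinite order. By Smith theory and cocompactness, it has finitely many conjugacy classes of elements of prime order. Some normal subgroup of finite index avoids them all, and this subgroup is torsion-free.
\end{proof}

\section{Actions with few periodic points}\label{s10}

\begin{prop}\label{periodic}
Let $\Gamma$ act transitively on an infinite set, and suppose that the set $\Phi$ of periodic points of some $t\in\Gamma$ is finite and non-empty. Then $t$ has infinite order and $\Gamma$ is not cubically covered.
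\end{prop}

\begin{proof}
The first claim is clear. The setwise stabiliser $H$ of $\Phi$ contains $t$ and has infinite index. Suppose that every finite subset of $\Gamma$ is covered by $D$ cubic sets. By van der Waerden's theorem, there is $M$ such that every colouring of $\{0,\ldots,M\}$ with $D$ colours has a monochromatic arithmetic progression of length three. Choose $g_0,\ldots,g_D$ in distinct left cosets of $H$, and cover the elements $g_jt^i$, for $0\leq j\leq D$ and $0\leq i\leq M$, by $D$ cubic sets.

For each $j$, one of these sets contains $w$, $wh$ and $wh^2$, where $w\in g_j\cyc$ and $h$ is a non-trivial power of $t$. Let $gagbg^{\pm1}c=1$ be its equation and put $u:=h^{aw}$. As in Section \ref{s9}, there is $h'\in\Gamma$ such that $u^kh^k(h')^k=1$ for $k=1,2$. Hence $u^2h^2=(uh)^2$, and $u$ commutes with $h$.

It follows that $u$ permutes $\Phi$, so the points of $\Phi$ are periodic for $u$. The set of periodic points of $u$ is $(aw)^{-1}\Phi$. Therefore $aw\in H$, that is, $g_j\in a^{-1}H$. Two indices $j$ use the same cubic set, which contradicts the choice of the $g_j$.
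\end{proof}

Together with Theorem \ref{main}, this proves Corollary \ref{classes} (ii). If $\Gamma$ acts on a hyperbolic space with two independent loxodromic elements, we apply it to the orbit of a boundary point fixed by one of them. For Thompson's group $F$, we use the dyadic rationals in $(0,1)$ and an element whose only fixed point there is $1/2$. For $T$ and $V$, we use the same element acting on the dyadic rationals in $[0,1)$.

\end{document}
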